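\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}\newcommand{\Lc}{\mathcal L}
\newcommand{\N}{\mathcal N}\newcommand{\J}{\mathcal J}\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}\newcommand{\I}{\mathcal I}\newcommand{\fK}{\mathfrak K}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{The component theorem for fusion systems, the odd prime case}
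\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $\F$ a saturated fusion system over a finite $p$-group. A component theorem produces, among the components of the centralizers of elements of order $p$, one which is terminal. For $p=2$ such a theorem, with some exceptional configurations, is due to Aschbacher. In this paper we prove the theorem for every odd prime. There are no exceptional configurations, and the components need not be known fusion systems. In particular, an almost simple fusion system at an odd prime is of characteristic $p$-type or has a terminal component.
\end{abstract}

\maketitle

\section{Introduction}

The analysis of the simple groups of component type starts from Aschbacher's Component Theorem \cite{A75}. Up to small exceptions, it replaces an arbitrary component of an involution centralizer by one which remains a component in the centralizer of every involution centralizing it, and which commutes with none of its conjugates. In his programme for the simple $2$-fusion systems, Aschbacher proves a similar result \cite[Theorem 8.1.5]{A19}: apart from some small cases, a maximal component is terminal or is a homomorphic image of a component of the whole system. An account is given in \cite[Section 2]{HL}.

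Components, E-balance and the division into component type and characteristic $p$-type are available at all primes \cite{A11,AKO}. However, to our knowledge there has been no component theorem for fusion systems at odd primes. The $p$-component uniqueness theorems of \cite{GLS4} concern simple groups whose proper simple sections are known. At odd primes exotic fusion systems are abundant, and so neither the system nor its components can be taken from a list. Moreover, a component of a local subsystem need not have a centralizer in the whole system; this obstacle is discussed in the introduction of \cite{Hreg}. Our purpose is to prove the component theorem at all odd primes.

Let $\F$ be a saturated fusion system over the $p$-group $S$, and let $\K$ be a quasisimple subsystem with Sylow subgroup $T_\K$. A subgroup $P$ \emph{centralizes} $\K$ if $\K\subseteq C_\F(P)$. Let $\I(\K)$ be the set of elements $x\in C_S(T_\K)$ of order $p$ such that, for some $\varphi\in\Hom_\F(T_\K\gen x,S)$, the element $x\varphi$ is fully centralized and $\K^\varphi$ is a component of $C_\F(x\varphi)$. Let $\mathfrak C(\F)$ be the set of those $\K$ with $\I(\K)\ne\emptyset$.

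Suppose that $x\in\I(\K)$, that $y\in C_S(x)$ has order $p$ and that $\gen{x,y}$ centralizes $\K$. After conjugation, $y$ is fully centralized in $\F$ and $x$ is fully centralized in $C_\F(y)$. The components $\Lc$ of $C_\F(y)$ with $[T_\K,T_\Lc]\ne1$, and their conjugates, are the \emph{pumpups} of $\K$. We call $\K$ \emph{maximal} if $\Lc/Z(\Lc)\cong\K/Z(\K)$ for every $\Lc$ which is reached from $\K$ by a chain of pumpups. By Lemma~\ref{pump}, this holds whenever $\K/Z(\K)$ has as many morphisms as possible.

Write $\K\perp\Lc$ if $T_\Lc$ centralizes $\K$, every element of order $p$ in $T_\Lc$ lies in $\I(\K)$, and the same is true with $\K$ and $\Lc$ interchanged. Adapting the terminology of \cite{A19}, we call $\K\in\mathfrak C(\F)$ \emph{terminal} if $\K$ and its conjugates satisfy the following conditions.
\begin{itemize}
\item[(T1)] If $P$ centralizes $\K$ and meets $\I(\K)$, then every element of order $p$ in $P$ lies in $\I(\K)$.
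\item[(T2)] If $x$ is fully centralized of order $p$ and $\K$ is a component of $C_\F(x)$, then no other component of $C_\F(x)$ is $\F$-conjugate to $\K$. In particular, $\K$ is normal in $C_\F(x)$.
\item[(T3)] There is no conjugate $\Lc$ of $\K$ with $\K\perp\Lc$.
\end{itemize}

\begin{theorem*}
Let $p$ be an odd prime, $\F$ a saturated fusion system over a finite $p$-group and $\K$ a maximal member of $\mathfrak C(\F)$. Then $\K$ is terminal, or $\F$ has a component $\Lc$ with $\Lc/Z(\Lc)\cong\K/Z(\K)$.
\end{theorem*}

Recall that $\F$ is of \emph{characteristic $p$-type} if $N_\F(P)$ is constrained for all fully normalized $P\neq1$.

\begin{corollary}\label{cor1}
Suppose that $p$ is odd and $F^*(\F)$ is simple. Then every maximal member of $\mathfrak C(\F)$ is terminal. In particular, $\F$ is of characteristic $p$-type or $\mathfrak C(\F)$ has a terminal member.
\end{corollary}

For a terminal component we also obtain tight embedding at the level of $p$-subgroups. We do not construct a centralizer subsystem.

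\begin{corollary}\label{cor2}
Let $\F$ be as in Corollary~\ref{cor1} and $\K$ be maximal. Let $\mathcal T$ be the set of $\F$-conjugates of subgroups which centralize some conjugate $\Lc$ of $\K$ and meet $\I(\Lc)$. If $P\in\mathcal T$ is fully normalized, then some conjugate of $\K$ is normal in $N_\F(P)$. Furthermore, distinct maximal members of $\mathcal T$ intersect trivially.
\end{corollary}

The classification of the finite simple groups enters only in Section~\ref{sec:K}, through the list of groups with a strongly $p$-embedded subgroup. This list is applied to one automizer in $\F$.

For the proof we suppose that $\K$ is not terminal. In Section~\ref{sec:comp} we maximize the number of components of the given maximal type in a centralizer, a device used for involutions in \cite[Section 5]{PS}. This yields subsystems $\K_1,\dots,\K_n$, $n\ge2$, with $\K_i\perp\K_j$ for $i\neq j$. Section~\ref{sec:setup} provides a substitute for their missing normalizer, and reduces the Theorem to showing that certain $p$-subgroups cannot be attached to two such configurations.

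Suppose that a $p$-subgroup is attached to two of them. Then we meet commuting trivial intersection subgroups, as in the theory of tightly embedded subgroups \cite{A76}. Section~\ref{sec:two} shows, for $n=2$, that these subgroups are central in the product of the $\K_i$. Section~\ref{sec:simple} deals with simple components. In Section~\ref{sec:centre}, where the centre is non-trivial, the contradiction comes from a central element which is conjugate to a non-central element of the product.

\section{Preliminary results on fusion systems}

Throughout, $p$ is odd and maps are written on the right. General results on fusion systems, such as Alperin's fusion theorem, are taken from \cite{AKO}. In this section $\N$ is a saturated fusion system over $S$, and $\J$ is the product of a set of components of $\N$. We use the following known facts.

\begin{itemize}
\item[(F1)] $E(\N)$ is the central product of the components, and the product of an $\N$-invariant set of components is normal. A component $\K$ satisfies $\K=O^p(\K)=O^{p'}(\K)$ and $O_p(\K/Z(\K))=1$; so $T_\K/Z(\K)$ is non-abelian. If $\N_0$ is normal in $\N$, then $\K$ is a component of $\N_0$ or $T_\K$ centralizes the Sylow subgroup of $\N_0$ \cite[Chapter 9]{A11}.
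\item[(F2)] There is a largest subgroup $C_S(\J)$ which centralizes $\J$. It is strongly closed if $\J$ is normal \cite[Chapter 6]{A11}, \cite{Hsub}.
\item[(F3)] If $P$ normalizes $\J$, there is a unique saturated subsystem $\J P$ over $T_\J P$ with $O^p(\J P)=\J$. It is generated by inner automorphisms, together with automorphisms $\beta$ of subgroups $R$ such that $R\cap T_\J$ is centric and radical in $\J$, $[R,\beta]\le T_\J$ and $\beta|_{R\cap T_\J}$ lies in $\J$. If $\J$ is normal, each $\varphi\in\Hom_\N(P,S)$ is a product $\psi\alpha$, where $\psi$ is in $\J P$ and $\alpha$ is defined on $T_\J(P\psi)$ \cite{H13}, \cite[Section 2]{Hsub}. A centric radical subgroup of $\J$ contains $Z(\J)$ and is the product of its intersections with the Sylow subgroups of the components (apply \cite[Lemma 3.1]{AOV} modulo $Z(\J)$).
\item[(F4)] Let $P$ be fully normalized. Then $C_\N(P)$ is normal in $N_\N(P)$. If $\J$ is normal, then $P$ is fully normalized in $\J P$, and there is a subsystem $N_\J(P)$ over $N_{T_\J}(P)$ which is normal in both $N_{\J P}(P)$ and $N_\N(P)$ \cite[8.24]{A11}, \cite[Section 2.1]{HL}.
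\item[(F5)] If $P$ is fully normalized, then $E(N_\N(P))\subseteq E(\N)$ \cite[Theorem 7]{A11}.
\end{itemize}

\begin{lemma}\label{frat}
Suppose that $\J$ is normal and $\varphi\in\Hom_\N(P,S)$.
\begin{enumerate}
\item[(i)] For $s\in P$, the elements $s$ and $s\varphi$ normalize equally many components of $\J$.
\item[(ii)] If $P\le T_\J C_S(\J)$, then $\varphi=\psi\alpha$, where $\psi$ is the restriction of a morphism of $\J$ extended by the identity on $C_S(\J)$, and $\alpha$ is defined on $T_\J(P\psi)$ and permutes the components of $\J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use (F3). Modulo $T_\J$, the morphisms of $\J P$ are conjugations by elements of $P$, which gives (i). In (ii), uniqueness shows that $\J P$ is the central product of $\J$ with the fusion system of the group $T_\J P\cap C_S(\J)$. Conjugation by an element of this group can be absorbed into $\alpha$.
\end{proof}

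\begin{lemma}\label{cent}
Let $\K$ be a component of $\N$ and $T=T_\K$.
\begin{enumerate}
\item[(i)] If $P\le C_S(\K)$ is fully normalized, then $\K$ is a component of $N_\N(P)$ and of $C_\N(P)$.
\item[(ii)] $C_S(T)'$ centralizes $\K$.
\item[(iii)] $T$ has a subgroup of exponent $p$ whose image in $T/Z(\K)$ has order at least $p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\E=E(\N)$. Then $\K$ is normal in $\E P$, and $N_\K(P)=\K$. By (F4), $\K$ is a component of $N_{\E P}(P)$. By (F1) and (F4) it is then a component of $N_\E(P)$, of $N_\N(P)$ and of $C_\N(P)$.

(ii) Put $C=C_S(T)$, and let $U$ be centric in $\K$. A $p'$-element of $\Aut_\K(U)$ extends in $\K C$ to a $p'$-automorphism $\beta$ of $UC$. As $O^p(\K C)=\K$, we have $[C,\beta]\le C_T(U)=Z(U)\le Z(UC)$. So $\beta$ centralizes $C'$, and Alperin's theorem gives (ii).

(iii) A $p'$-automorphism of a $p$-group of odd order is trivial if it fixes all elements of order $p$. Hence there is $y\in T\setminus Z(\K)$ of order $p$. Work modulo $Z(\K)$. If $\gen y$ is not normal in $T$, it commutes with another of its $T$-conjugates. If it is normal, then it is central but not strongly closed, and so it commutes with another of its $\K$-conjugates. In either case $y$ and a suitable conjugate generate a subgroup of $T$ of class at most $2$ which is as required.
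\end{proof}

The \emph{support} of a subgroup $P\le T_{E(\N)}$ is the set of components $\Lc$ for which the projection of $P$ to $T_\Lc/Z(\Lc)$ is non-trivial. The next result is a form of Aschbacher's pumpup lemma (compare \cite[Chapter 10]{A11}).

\begin{lemma}\label{pump}
Let $x$ be fully centralized of order $p$, and $\K$ be a component of $C_\N(x)$. Put $T=T_\K$ and $\E=E(\N)$. Then $\K\subseteq\E$ and the support of $T$ is one $\gen x$-orbit. For $\Lc$ in this orbit, projection embeds $\K/(T\cap Z(\E))$ in $\Lc/Z(\Lc)$. If $\Lc^x=\Lc$ and $\Lc/Z(\Lc)\cong\K/Z(\K)$, then $\Lc=\K$.
\end{lemma}

\begin{proof}
By (F5), $\K\subseteq\E$. By (F1) and (F4) we may assume that $\N=\E\gen x$. Let $\J$ be the product of an orbit in the support of $T$. For $t\in T$ let $t_\J\in T_\J$ be its projection, which is defined modulo $Z(\J)$. Then $t\mapsto[t_\J,x]$ is a homomorphism from $T$ to $Z(\J)/[Z(\J),x]$. By (F3), a morphism defined on $\gen{t,x}$ extends to $\gen{t,t_\J,x}Z(\J)$, and acts on $Z(\J)$ as a power of $x$. So our homomorphism is constant on $\K$-classes, and is trivial as $\K=O^p(\K)$. Thus we may take $t_\J\in C_{T_\J}(x)$.

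The kernel of the projection to $T_\J/Z(\J)$ is strongly closed in $\K$. Since $\K=O^p(\K)=O^{p'}(\K)$, the image is not abelian. Therefore $T$ does not centralize $C_{T_\J}(x)$, and $\K\subseteq N_\J(\gen x)$ by (F1) and (F4). Hence $T\le T_\J$ and $\K\subseteq\J$. As $x$ centralizes $T$, the projections to the members of the orbit all have kernel $T\cap Z(\E)$.

In the last statement, the central product $\K Z(\Lc)$ is a saturated subsystem of $\Lc$ with the same quotient by $Z(\Lc)$. It equals $\Lc$ by Alperin's theorem, and $\Lc=O^p(\Lc)=\K$.
\end{proof}

The choice of a maximal intersection in the next lemma is familiar from \cite{Go}.

\begin{lemma}\label{quad}
Let $R$ be essential in $\N$ and $H=\Aut_\N(R)$. Let $H_0\ge\Aut_S(R)$ be such that $H_0/\Inn(R)$ is strongly $p$-embedded in $H/\Inn(R)$. Suppose that $A$ is an abelian normal subgroup of $R$, and that $z\in N_S(R)\setminus R$ centralizes $A$ and $R/A$. Choose $h\in H\setminus H_0$ with $I=A\cap A^h$ of maximal order, and put $B=A^h$ and $v=c_z^h$. Then
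\begin{enumerate}
\item[(i)] $|A^k\cap A^l|\le|I|<|A|$ whenever $H_0k\ne H_0l$;
\item[(ii)] commutation with $z$ and with $v$ gives isomorphisms $B/I\to A/I$ and $A/I\to B/I$;
\item[(iii)] some element of $N_H(A)$ acts on $A$ with even order.
\end{enumerate}
\end{lemma}

\begin{proof}
A $p$-element of $H\setminus\Inn(R)$ fixes exactly one coset of $H_0$. So $\gen{c_z,v}$ is not a $p$-group, and $A\ne B$. This gives (i). It follows that $B\cap B^z=I=A\cap A^v$. Hence both homomorphisms in (ii) are injective, and so bijective.

By (ii), $\gen{c_z,v}$ acts on $AB/I\cong(A/I)^2$ as the group generated by $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&\gamma\\0&1\end{smallmatrix}\right)$, for some $\gamma\in\Aut(A/I)$. Reduce modulo a maximal ideal of $\mathbb Z[\gamma]$. Dickson's list \cite[II.8.27]{Hu} then shows that this subgroup of $\SL_2(\mathbb Z[\gamma])$ contains an involution $\tau$. By the Cayley--Hamilton theorem $\operatorname{tr}(\tau)\tau=2$. So $\tau$ is scalar, and (iii) follows.
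\end{proof}

\section{A property of the known simple groups}\label{sec:K}

\begin{lemma}\label{spe}
Let $H_0$ be strongly $p$-embedded in the finite group $H$, and $P$ be a Sylow $p$-subgroup of $H_0$. Let $U_1,U_2$ be non-trivial normal subgroups of $P$ with $U_1\cap U_2=1$. Assume that $N_H(P_0)$ permutes $U_1\cap P_0$ and $U_2\cap P_0$ whenever $1\ne P_0\le P$. Then $O_{p'}(H)\le H_0$ and $L=F^*(H/O_{p'}(H))\cong\Alt(2p)$. For a suitable such isomorphism, $U_1$ and $U_2$ are generated by $p$-cycles with complementary supports $\Delta_1,\Delta_2$, and the image of $H_0$ meets $L$ in the stabilizer of $\{\Delta_1,\Delta_2\}$.
\end{lemma}

\begin{proof}
As $H$ has $p$-rank at least $2$, $O_{p'}(H)\le H_0$ and we may factor it out. By \cite[Theorem 7.6.1]{GLS3} (see also \cite[Proposition 2.5]{PS2}), $L$ is one of
\begin{itemize}
\item[(a)] $\PSL_2(p^a)$ with $a\ge2$, $\PSU_3(p^a)$, or ${}^2\mathrm G_2(p^a)$ with $p=3$ and $a\ge3$;
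\item[(b)] $\PSL_2(8)$ with $p=3$, ${}^2\mathrm B_2(32)$ or $\mathrm{McL}$ with $p=5$, or $\mathrm J_4$ with $p=11$;
\item[(c)] $\PSL_3(4)$ or $\mathrm M_{11}$ with $p=3$, or ${}^2\mathrm F_4(2)'$ or $\mathrm{Fi}_{22}$ with $p=5$;
\item[(d)] $\Alt(2p)$ with $p\ge5$.
\end{itemize}
In every case $Z(P)\le P_0=P\cap L$. So the groups $U_i\cap\Omega_1(Z(P_0))$ are non-trivial and are permuted by $N_L(P_0)$. In (b), $Z(P_0)$ is cyclic. In (c), $P_0$ has order $p^2$ and $N_L(P_0)$ is transitive on its $p+1$ subgroups of order $p$. Both are impossible.

In (a), $Z(P_0)$ is the additive group of $\mathrm{GF}(p^a)$, and $N_L(P_0)$ induces multiplication by every non-zero square. The fourth powers then preserve a proper non-zero subgroup, and so lie in a proper subfield. This forces $p^a=9$. In $\PSU_3(9)$ all non-zero scalars are induced and the squares act irreducibly. Hence $L=\PSL_2(9)\cong\Alt(6)$.

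In $\Alt(2p)$ the normalizer of $P_0$ has two orbits on the subgroups of order $p$, of lengths $2$ and $p-1$, and the first consists of groups of $p$-cycles. For $p=3$ the orbits are interchanged in $\Aut(L)$. Finally, $N_L(P_0)$ and the $C_L(U_i)$ generate the stabilizer of $\{\Delta_1,\Delta_2\}$, which is maximal in $L$.
\end{proof}

\section{The components of $C_G(y)$}\label{sec:comp}

By \cite{LS} there is a group $G$, in general infinite, such that $\F=\F_S(G)$ and every finite $p$-subgroup of $G$ is conjugate into $S$. We use $G$ only to avoid repeated passage to fully normalized conjugates. From now on, $p$-subgroups are finite.

Saturation has the following consequences for a $p$-subgroup $P$ of $G$. Sylow's conjugacy and containment theorems hold in $N_G(P)$ and in $C_G(P)$. The fusion systems of these groups are isomorphic to the normalizer and the centralizer in $\F$ of a fully normalized conjugate of $P$. A Sylow subgroup of $N_G(P)$ contains a Sylow subgroup of $C_G(P)$ and induces a Sylow subgroup of $\Aut_G(P)$.

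We allow subsystems to be conjugated by arbitrary elements of $G$. Thus $P$ centralizes $\K$ if it centralizes $T_\K$ and all morphisms of $\K$ are induced by $C_G(P)$. We call $\K$ a \emph{component of $C_G(P)$} if it is a component of the fusion system of $C_G(P)$ on some Sylow subgroup. By Lemma~\ref{frat}(ii), any Sylow subgroup containing $T_\K$ will then do. Accordingly $\I(\K)$ is now a subset of $G$.

\begin{hypothesis}\label{hyp1}
The set $\fK$ consists of the $G$-conjugates of a fixed maximal member of $\mathfrak C(\F)$ and of all its iterated pumpups.
\end{hypothesis}

We assume this until the end of Section~\ref{sec:centre}. A component which belongs to $\fK$ is called a \emph{$\fK$-component}. Let $r$ be the largest number of $\fK$-components carried by a Sylow subgroup of $C_G(x)$, as $x$ runs over the elements of order $p$. Lemmas~\ref{cent}(i) and \ref{pump} give the next statement at once.

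\begin{lemma}\label{dich}
Let $\K\in\fK$ and $x\in\I(\K)$. Suppose that $y\in C_G(x)$ has order $p$ and $\gen{x,y}$ centralizes $\K$. Choose a Sylow subgroup $S_y\ge T_\K\gen x$ of $C_G(y)$ in which $x$ is fully centralized. Then either $y\in\I(\K)$, or the support of $T_\K$ consists of $p$ $\fK$-components $\Lc$ which are permuted transitively by $x$, and $T_\K$ projects onto each $T_\Lc/Z(\Lc)$. \qed
\end{lemma}

\begin{lemma}\label{p2}
Let $\K\in\fK$, $y$ have order $p$, and $Y\le C_G(y)$ be a $p$-subgroup of order at least $p^2$. Suppose that $Y\gen y$ centralizes $\K$ and that all elements of order $p$ in $Y$ lie in $\I(\K)$. Then $y\in\I(\K)$.
\end{lemma}

\begin{proof}
Assume not, and work in a Sylow subgroup of $C_G(y)$ containing $YT_\K$. By Lemmas~\ref{dich} and \ref{frat}(ii), the support of $T_\K$ has $p$ members $\Lc$, and $T_\K$ projects onto each $T_\Lc/Z(\Lc)$. Some $x\in Y$ of order $p$ fixes all of them. Then $x$ centralizes $T_\Lc/Z(\Lc)$ and hence $T_\Lc'$. Take a morphism $\varphi$ defined on $T_\K T_\Lc'\gen x$ with $x\varphi$ fully centralized. By Lemma~\ref{frat}(ii), the support of $T_\Lc'\varphi$ is a single member of the support of $T_\K\varphi$. It is fixed by $x\varphi$, contrary to Lemma~\ref{dich}.
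\end{proof}

A \emph{frame} is a set $\{\K_1,\dots,\K_n\}\subseteq\fK$ with $n\ge2$ and $\K_i\perp\K_j$ for $i\ne j$.

\begin{lemma}\label{exist}
If $r\ge2$, then there is a frame.
\end{lemma}

\begin{proof}
Let $\K_1,\dots,\K_r$ be the $\fK$-components on a Sylow subgroup of some $C_G(x)$, and let $y\in T_{\K_i}$ have order $p$. Apply Lemma~\ref{dich} to all $\K_j$ with $j\ne i$, using one Sylow subgroup $S_y$. Their supports are disjoint, since the $T_{\K_j}$ commute and the groups $T_\Lc/Z(\Lc)$ are non-abelian. As $r-2+p>r$, no support has size $p$. So $y\in\I(\K_j)$ for all $j\neq i$.
\end{proof}

\section{The standard setup and notation}\label{sec:setup}

Until the end of Section~\ref{sec:centre} we assume the following.

\begin{hypothesis}\label{hyp2}
Hypothesis~\ref{hyp1} holds, and $\Sigma=\{\K_1,\dots,\K_n\}$ is a frame with $n$ maximal.
\end{hypothesis}

Put $T_i=T_{\K_i}$ and
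$$W=T_1\cdots T_n,\quad Z=Z(\K_1)\cdots Z(\K_n),\quad X_i=T_iZ,\quad D_i=\prod_{j\ne i}X_j .$$
Choose $y_i\in Z(T_i)$ of order $p$, taking $y_i\in Z(\K_i)$ if $Z(\K_i)\ne1$. Applying (F2) in $C_G(y_j)$ for some $j\ne i$, we see that $D_i$ centralizes $\K_i$. Hence $W/Z$ is the direct product of the groups $X_i/Z$. These are non-abelian and have equal orders. Set
$$\X=\bigcup_i D_i^\#,\qquad J(y)=\{i\mid y\in D_i\}\quad\text{for }y\in\X.$$
By the choice of $y_i$, we have $D_i\le\prod_{j\in J(y_i)}T_j$. For a conjugate $\Sigma^*$ of $\Sigma$ we write $W^*$, $Z^*$, $X_i^*$, $\X^*$ and so on.

\begin{lemma}\label{comps}
Let $y\in\X$ have order $p$. The $\fK$-components on a Sylow subgroup of $C_G(y)$ containing $C_W(y)$ are precisely the $\K_i$ with $i\in J(y)$.
\end{lemma}

\begin{proof}
If $i\in J(y)$ and $j\ne i$, then $|C_{T_j}(y)|\ge p^2$, since $y$ induces an inner automorphism on the non-abelian group $T_j$. So $y\in\I(\K_i)$ by Lemma~\ref{p2}. Suppose that $\Lc$ is a further $\fK$-component.

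Assume first that $y\in Z(T_1)$. Then $\Lc\notin\Sigma$. For $j\ne1$, the group $T_j\gen y$ centralizes $\Lc$, and $T_\Lc$ centralizes $\K_j$. Let $t\in T_j$ have order $p$. Since $\K_1$ is a component of $C_G(t)$, the element $y$ lies in the layer on each Sylow subgroup of $C_G(t)$ containing it, and so fixes all the components. Thus $t\in\I(\Lc)$ by Lemma~\ref{dich}. In particular $y_2\in\I(\Lc)$. Repeating the argument with $y_2$ in place of $y$ gives the same conclusions for $j=1$. Finally, let $t\in T_\Lc$ have order $p$ and let $k\ne j$. Then $T_k\gen t$ centralizes $\K_j$ in $C_G(y_k)$, and $t\in\I(\K_j)$ by Lemma~\ref{p2}. So $\Sigma\cup\{\Lc\}$ is a frame, a contradiction.

In general we may suppose that $1\in J(y)$. Then $\gen{y,y_1}$ centralizes $\Lc$, and $y$ lies in the layer of $C_G(y_1)$. So $y_1\in\I(\Lc)$ as before. Consider the number of $\fK$-components of $C_G(y_1)$ which are centralized by $\gen{y,y_1}$. By Lemma~\ref{frat}(ii), it is the same on all Sylow subgroups containing $y$. On one which contains $W$ it is $|J(y)\cap J(y_1)|$, by the first case. On one which contains $C_W(y)$ and $T_\Lc$ it is larger. This is a contradiction.
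\end{proof}

Each morphism $\psi\colon U\to T_i$ of $\K_i$ extends in $G$ to a map $\psi\times1$ on $UD_i$ which is the identity on $D_i$. These maps generate the central product $\E$ of the $\K_i$. Call a map between subgroups of $W$ \emph{regular} if it is a morphism of $\E$ followed by conjugation by an element of $N_G(\Sigma)$. Regular maps are closed under composition and inversion. Up to a permutation of the indices, a regular map preserves the intersections with $Z$, with the $X_i$ and with the $D_i$. It extends to a regular map on the product of the projections of its domain, where projections are understood to contain $Z$.

\begin{lemma}\label{reg}
Let $P\le W$ and let $y\in Z(P)\cap\X$ have order $p$. If $g\in G$, $y^g\in\X$ and $P^g$ normalizes $\Sigma$, then $P^g\le W$ and $c_g|_P$ is regular.
\end{lemma}

\begin{proof}
Choose Sylow subgroups of $C_G(y)$ and $C_G(y^g)$ which contain $C_W(y)$ and $P^gC_W(y^g)$ respectively. Write $g=ch$, where $c\in C_G(y)$ and $h$ conjugates the first to the second. By Lemma~\ref{comps}, $h$ maps the $\K_i$ with $i\in J(y)$ to members of $\Sigma$. Their product $\J$ is normal in the fusion system of $C_G(y)$, and $C_W(y)$ is the product of $T_\J$ and a subgroup centralizing $\J$. Apply Lemma~\ref{frat}(ii) to $c_c|_P$. The first factor is regular and the second is defined on $T_\J$. So it suffices to show that $c_g|_P$ is regular when $T_1\le P\le W$, $\K_1^g=\K_j$ and $P^g$ normalizes $\Sigma$.

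In this situation choose Sylow subgroups of $C_G(T_1)$ and $C_G(T_j)$ which contain $D_1$ and $\gen{D_j,(P\cap D_1)^g}$ respectively. Again write $g=ch$, where now $c\in C_G(T_1)$ and $h$ conjugates the first to the second. Lemma~\ref{comps}, applied to $y_1^h\in Z(T_j)$, shows that $\Sigma^h=\Sigma$. Factorize $c_c|_P=\psi\alpha$ by Lemma~\ref{frat}(ii) in $C_G(y_1)$, using the product of the $\K_i$ with $i\in J(y_1)$. Then $\psi$ is regular and $\alpha$ is defined on $W$. If $1\in J(y_1)$, then $\alpha$ permutes $\Sigma$. Otherwise $\psi$, and hence $\alpha$, is the identity on $T_1$, and again $\alpha$ permutes $\Sigma$.
\end{proof}

A \emph{label} of a $p$-subgroup $P$ is a non-empty set $P\cap\X^*$, where $\Sigma^*$ is a conjugate of $\Sigma$ normalized by $P$. The group $\Out_G(P)$ permutes the labels of $P$. A label \emph{extends} to a $p$-subgroup $P_1\ge P$ if it is contained in a label of $P_1$.

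\begin{lemma}\label{label}
Let $P$ be a $p$-subgroup.
\begin{enumerate}
\item[(i)] Suppose that $P$ normalizes $\Sigma$ and $\Sigma^*=\Sigma^{g^{-1}}$, and that $P\cap\X\cap\X^*\ne\emptyset$. Then $c_g$ is regular on $P\cap W$. The intersections of $P$ with $W$, $\X$, $Z$ and $X_i$ equal those with $W^*$, $\X^*$, $Z^*$ and, after renumbering, $X_i^*$. In particular, distinct labels are disjoint.
\item[(ii)] If in addition $P\cap Z\ne1$, then each element of $P$ fixes equally many members of $\Sigma$ and of $\Sigma^*$.
\item[(iii)] If $y\in Z(P)$ is conjugate to an element of $\X$, then $y$ lies in a label of $P$.
\item[(iv)] A label $\lambda$ of $P$ extends to every $p$-subgroup $P_1\geq P$ which normalizes a non-trivial subgroup contained in $\lambda\cup\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $y\in P\cap D_i\cap\X^*$ of order $p$. The normal subgroup $P\cap D_i$ of $P\cap W$ contains a central element $z$ of order $p$. Lemma~\ref{reg}, applied to $\gen{y,z}$, gives $z^g\in\X$. A second application shows that $c_g$ is regular on $P\cap W$. The rest follows by symmetry.

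(ii) Take $a\in Z(P)\cap Z$ of order $p$. Both $PW$ and $PW^*$ lie in $C_G(a)$. Now use Sylow's theorem with Lemmas~\ref{comps} and \ref{frat}(i).

(iii) By (i), applied to $\gen y$, we may assume that $y$ has order $p$. We may also assume that $y\in D_1$ and that $P\ge C_W(y)$ is a Sylow subgroup of $C_G(y)$. Then $P$ permutes the $\K_i$ with $i\in J(y)$ and normalizes the product $T$ of their Sylow subgroups. A Sylow subgroup of $N_G(T)$ containing $P$ contains $W^c$ for some $c\in C_G(T)$. For $s\in P$, both $\Sigma^c$ and $\Sigma^{cs}$ contain $\K_1$. So they are equal by Lemma~\ref{comps} applied to $y_1$. Thus $P$ normalizes $\Sigma^c$. Finally, (i) applied to $\gen{y,y_1}$ gives $y\in\X^c$.

(iv) As $P_1$ centralizes an element of $\lambda$, this follows from (i) and (iii).
\end{proof}

\begin{lemma}\label{commute}
Suppose that $\Sigma$ and $\Sigma^*$ give distinct labels of $P$. Then $[P\cap X_i,P\cap X_j^*]=1$ for all $i,j$.
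\end{lemma}

\begin{proof}
Let $a\in P\cap X_i$ and $b\in P\cap X_j^*$. Then $[a,b]$ lies in $X_iX_i^b$ and in $X_j^*X_j^{*a}$. These groups are contained in $\X\cup\{1\}$ and $\X^*\cup\{1\}$ respectively. For $n=2$ this is because $p$ is odd, so that $P$ normalizes each factor. Hence $[a,b]=1$.
\end{proof}

\begin{lemma}\label{sylow}
A $p$-subgroup which contains $W$ normalizes $\Sigma$. If it also contains $W^*$, then $\Sigma^*=\Sigma$.
\end{lemma}

\begin{proof}
Suppose first that $P\ge WW^*$ normalizes both frames. If the two labels are equal, then $\Sigma=\Sigma^*$ by Lemma~\ref{label}(i), since a regular automorphism of $W$ preserves $\Sigma$. Otherwise $[W,W^*]=1$. Take $y\in(T_1^*)'\cap Z(T_1^*)$ of order $p$. By Lemma~\ref{cent}(ii) in $C_G(y_2)$, the group $T_2\gen y$ centralizes $\K_1$. So $y\in\I(\K_1)$ by Lemma~\ref{p2}, and $\K_1\in\Sigma^*$ by Lemma~\ref{comps}. This is impossible, as $T_1$ is non-abelian.

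Now let $P\ge W$ be arbitrary. The first paragraph shows that $N_P(\Sigma)$ is self-normalizing in $P$, and so it equals $P$. The lemma follows.
\end{proof}

After conjugation we may assume that $W\le S$. Say that $\Sigma$ is \emph{stable} if $R\cap\X$ is non-empty and $\Aut_\F(R)$-invariant for every essential subgroup $R$ of $\F$.

\begin{lemma}\label{stable}
If $\Sigma$ is stable, then its members are components of $\F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{sylow}, $\Aut_\F(S)$ preserves $\Sigma$. So by Lemma~\ref{label}(i) and Alperin's theorem, $W$ is strongly closed and all $\F$-morphisms between its subgroups are regular. Thus the saturated subsystem $\E$ is weakly normal in $\F$. By Craven's theorem \cite{Cr}, $O^{p'}(\E)$ is then normal in $\F$. By (F1), the $\K_i$ are components of $O^{p'}(\E)$.
\end{proof}

The next three sections prove that $\Sigma$ is stable. Two distinct labels of a $p$-subgroup $R$ form a \emph{maximal pair} if there is no larger $p$-subgroup to which both extend. Any two distinct labels extend to a maximal pair. Given a maximal pair, we conjugate so that the labels are $\lambda=R\cap\X$ and $\lambda^*=R\cap\X^*$, and we put
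$$A_i=R\cap X_i,\qquad B_j=R\cap X_j^*.$$

\section{Frames with two components}\label{sec:two}

In this section $n=2$. A label $P\cap\X$ determines the two normal subgroups $P\cap X_1$ and $P\cap X_2$ of $P$, which we call its \emph{points}. Their intersection is $P\cap Z$. A $p$-element of $N_G(P)$ which fixes the label normalizes both points, and so Lemma~\ref{label}(iv) applies to it.

\begin{lemma}\label{pair2}
For a maximal pair, the groups $A_i$ and $B_j$ are abelian and have the same order. Furthermore, $A_i<X_i$ and $C_{X_i}(b)=A_i$ for all $b\in B_j^\#$.
\end{lemma}

\begin{proof}
Both labels extend to $RC_{X_i}(R)$, so $A_i\ne1$. Similarly $B_j\ne1$. Suppose that $A_i<X_i$, and take $u\in N_{X_i}(R)\setminus R$. By maximality $u$ does not fix $\lambda^*$, so $B_j\cap B_j^u=1$. Thus $b\mapsto[b,u]$ is an injection of $B_j$ into $A_i$. Also $B_j$ centralizes $A_iB_j^u\ge B_j$, and so is abelian. By Lemma~\ref{sylow}, this argument applies to a smallest of the four points. It follows that all four have the same order and that the argument applies to each of them.

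Let $b\in B_j^\#$. The group $B_jC_{X_i}(b)$ has a label containing $b$, and $B_j$ lies in one of its points. So $C_{X_i}(b)=C_{X_i}(B_j)$ by Lemma~\ref{commute}. Both labels extend to $RC_{X_i}(B_j)$, whence $C_{X_i}(b)=A_i$.
\end{proof}

\begin{proposition}\label{two}
If a $p$-subgroup $P$ has a label $P\cap\X$ and a further label, then $P\cap X_i\le Z$ for $i=1,2$.
\end{proposition}

\begin{proof}
Assume not. Among the $p$-subgroups $R$ with at least two labels, and with a label $\lambda$ whose point $A_1$ is not contained in its other point $A_2$, choose first $q=|A_1|$ and then $|R|$ maximal. Then $\lambda$ forms a maximal pair with every other label of $R$. So no non-trivial $p$-element of $H=\Out_G(R)$ fixes both $\lambda$ and another label. The proof of Lemma~\ref{pair2} gives a non-trivial $p$-element fixing $\lambda$ and one moving it. Hence the stabilizer $H_\lambda$ is strongly $p$-embedded in $H$.

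Consequently $\lambda$ extends to a Sylow subgroup $S_R$ of $N_G(R)$, and we may assume that $S_R$ normalizes $\Sigma$ and $\lambda=R\cap\X$. By maximality $C_{S_R}(R)\le R$, so $S_R/R$ is a Sylow subgroup of $H$. Let $U_i\ne1$ be the image of $N_{X_i}(R)$ in $S_R/R$.

\medskip\noindent(1) \emph{There is a point $B$ of another label with $A_1B=A_2B$.}\medskip

Suppose not. For a point $A$, let $C_A$ be the image in $H$ of the centralizer of $R/A$ in $\Aut_G(R)$. If $B$ is a point of another label, then $C_{A_1}$ normalizes $A_1B$, while $[B,u]=A_2$ for $u\in N_{X_2}(R)\setminus R$. So $U_2\cap C_{A_1}=1$. As $U_1\le C_{A_1}$, we get $U_1\cap U_2=1$. Let $R<R_0\le S_R$. An element of $N_H(R_0/R)$ fixes $\lambda$ and, by the extension axiom, is induced by $N_G(R_0)$. So it permutes the groups $R_0\cap X_i$. Hence Lemma~\ref{spe} applies. Let $H^+$ be the preimage of $\Alt(2p)$.

The group $C_{A_i}$ is normal in the stabilizer of $A_i$, which has index at most $2$ in $H_\lambda$. So its image modulo $O_{p'}(H)$ contains $\Alt(\Delta_i)$. The image of $C_{A_1}$ does not contain $\Alt(\Delta_2)$, because $U_2\cap C_{A_1}=1$. Therefore the elements of $H^+$ fixing $\Delta_1$ fix $A_1$, and those interchanging $\Delta_1$ and $\Delta_2$ interchange $A_1$ and $A_2$. We obtain an $H^+$-equivariant map $\Delta\mapsto A_\Delta$ from $p$-sets to points, with $A_{\Delta_i}=A_i$.

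Let $\Delta$ and $\Theta$ be distinct and not complementary. Then $A_\Delta A_\Theta$ has order $q^2$. It is normalized by $C_{A_\Delta}$ and $C_{A_\Theta}$, whose images generate a group containing $\Alt(\Delta\cup\Theta)$. So it contains the point of every $p$-subset of $\Delta\cup\Theta$. Thus $A_\Delta A_\Theta$ depends only on $\Delta\cup\Theta$, and does not change when this union is enlarged to a set of size $2p-1$. Any two sets of size $2p-1$ share at least $p+1$ elements. So all the groups $A_\Delta A_\Theta$ coincide and contain every $A_\Delta$. This contradiction proves (1).

\medskip
Put $V=A_1B=A_2B$, $X=X_1$ and $A=A_1$, and let $B=B_1$ belong to $\lambda^*$.

\medskip\noindent(2) \emph{$A$ is normal in $X$, and $C_A(u)=Z<A$ for all $u\in X\setminus A$.}\medskip

Let $N=N_X(V)$. Then $N>A$, $V\cap X=A$ and $[B,N]\le A$. Suppose that $N<X$, and take $w\in X\setminus N$ normalizing $NB$. Then $b\mapsto[b,w]A$ is a homomorphism from $B$ to $N/A$. If $b\ne1$ is in its kernel, then $b^w\in V$. So $C_X(b^w)$, which has order $q$, equals $A$. Hence $V^w\le C_{NB}(b^w)=V$, contrary to $w\notin N$.

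Therefore $|N:A|\ge q$, and $b^N=bA$ for all $b\in B^\#$. So each element of $V\setminus A$ has centralizer $A$ in $N$. But $N$ centralizes $A_2\not\le A$. Thus $N=X$. For $u\in X\setminus A$ we have $C_B(u)=1$, so $C_V(u)=A_2$ and $C_A(u)=A\cap Z<A$. In particular $Z\le A$, and (2) holds.

\medskip
Let $\K$ be the central product of $\K_1$ with $Z$, a fusion system over $X$. Put $\Gamma=\Aut_\K(A)$. Then $U=X/A$ is a Sylow $p$-subgroup of $\Gamma$. For each $t\in A$ there is $\hat t\in A_2$ with $t\hat t\in B$, and $\hat t\notin Z$ if $t\notin Z$.

\medskip\noindent(3) \emph{$\Gamma$ has even order.}\medskip

Let $t\in A\setminus Z$, and let $s$ be a $\K$-conjugate of $t$. Then $s\hat t\notin\X$, and $s\hat t$ is conjugate to $t\hat t\in\X^*$. So $C_W(s\hat t)$ has two labels, and $|C_X(s)|\le q$ by the choice of $q$. It follows that each subgroup of $A$ not contained in $Z$ is fully centralized in $\K$, with centralizer $A$. So its $\K$-automorphisms extend to $A$. By Lemma~\ref{quad}(iii), it is enough to find an essential subgroup $E/Z$ of $\K/Z$ and an element $z\in N_X(E)\setminus E$ which centralizes $(A\cap E)/Z$ and $E/(A\cap E)$.

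Choose $t\in A\setminus Z$ with $[t,X]\le Z$. By (2), $u\mapsto[t,u]$ embeds $U$ in $Z$, so $U$ is abelian. Suppose that $[A,u]\le Z$ for some $u\in X\setminus A$. Then $[a^x,u]=[a,u]$ for all $a\in A$ and $x\in X$, and so $[A,X]\le Z$ by (2). In this case any essential subgroup and any $z\in N_X(E)\setminus E$ will do.

Suppose that there is no such $u$. If $A\le E\le X$ and $\alpha\in\Aut_\K(E)$, then $A^\alpha=A$, since an element $u\in A^\alpha\setminus A$ would satisfy $[A,u]\le A\cap A^\alpha\le C_A(u)=Z$. As $O_p(\K/Z)=1$, some essential subgroup $E/Z$ does not contain $A/Z$. We take $z\in N_A(E)\setminus E$. This proves (3).

\medskip
Let $k\in\Gamma$ be an involution. Extending by the identity on $A_2$, we regard $\Gamma$ as a subgroup of $\Aut_G(V_0)$, where $V_0=AA_2=A_2(V_0\cap B_1)$. If $\gamma\in\Gamma$ normalizes $V_0\cap B_1$, then $[V_0\cap B_1,\gamma]\le B_1\cap A=1$, and so $\gamma=1$.

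Suppose that $k$ fixes some $t\in A\setminus Z$. Then it fixes $t\hat t$, and hence the label $V_0\cap\lambda^*$. So it maps $V_0\cap B_1$ to $V_0\cap B_2$. The same is true of every $\Gamma$-conjugate of $k$, and therefore $k\in Z(\Gamma)$. But $k$ centralizes $C_A(U)=Z$, so $k=1$ by the Thompson $A\times B$-Lemma, a contradiction.

Hence $k$ inverts $A/Z$. Then $[U,k]$ centralizes $A/Z$ and $Z$, and so $[U,k]\le O_p(\Gamma)\le U$. The $A\times B$-Lemma and (2) give $C_U(k)=1$. By the extension axiom, $k$ extends to an automorphism of $X$ of $2$-power order. It acts on $X/Z$ as a fixed-point-free involution. So $X/Z$ is abelian, which is the final contradiction.
\end{proof}

\section{Simple components}\label{sec:simple}

In this section $Z=1$, so $W=T_1\times\dots\times T_n$.

\begin{lemma}\label{meet}
Every essential subgroup $R$ of $\F$ meets each $T_i$ non-trivially.
\end{lemma}

\begin{proof}
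Suppose that $\mathcal O=\{i\mid R\cap T_i=1\}$ is not empty. As $p$ is odd and $T_i$ is not cyclic, there are elementary abelian subgroups $E_i<U_i\le T_i$, of orders $p$ and $p^2$, which are normal in $N_S(T_i)$ \cite[III.7.5]{Hu}. Choose them so that they are permuted by $S$. Put $E=\prod_{i\in\mathcal O}E_i$, $U=\prod_{i\in\mathcal O}U_i$ and $A=R\cap E$. Take $z\in N_E(R)\setminus R$, and adopt the notation of Lemma~\ref{quad}.

Choose $b\in B$ such that $I\gen b/I$ is a normal subgroup of $R/I$ of order $p$. For $s\in N_S(R)\setminus R$ we have $|B\cap B^s|\le|I|$. Therefore $N_S(I\gen b)=R$. Since $I\le Z(W)$, we get $C_W(b)\le R$, and so $b$ moves every $T_i$ with $i\in\mathcal O$. As $b^p$ centralizes $W$, both $U$ and $U/E$ are free modules for the group of order $p$ induced by $b$.

A non-trivial fixed point of $R$ on $U/E$ therefore lifts to an element $x\in C_U(b)\le R$. By Lemma~\ref{quad}(ii) we can multiply $x$ by an element of $A$ to arrange that $[x,v]\in I$. Then $[R,x]\le A\cap A^v=I$. In particular $[x,b,b]=1$. As $U$ is free and $p>2$, it follows that $b^w=bx$ for some $w\in U$.

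Now $R$ normalizes $(I\gen b)^w=I\gen{bx}$, so $w\in N_S(R)$. Also $w\notin R$, because $x\notin E$. The automorphism $v$ normalizes $I\gen{bx}\le A^{hw}$, and so it fixes the coset $H_0hw$ by Lemma~\ref{quad}(i). Hence $H_0hw=H_0h$. Thus $w$ fixes two cosets of $H_0$, a contradiction.
\end{proof}

\begin{proposition}\label{Z1}
If $Z=1$, then $\Sigma$ is stable.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{meet}, some $p$-subgroup $P$ has two labels for which all the groups $A_i=P\cap T_i$ and $B_j=P\cap T_j^*$ are non-trivial. Proposition~\ref{two} gives $n\ge3$. Choose the configuration so that the product of the orders of these $2n$ groups is maximal. We may assume that they generate $P$. By Lemma~\ref{commute}, $P$ normalizes every $T_i$ and $T_j^*$.

By symmetry we may assume that $A_1$ is a smallest of the $2n$ groups. Then $A_1<T_1$ by Lemma~\ref{sylow}. Take $u\in N_{T_1}(P)\setminus P$, so that $[P,u]\le A_1$. As $|B_1B_2|>|A_1|$, the element $u$ centralizes a non-trivial element of $B_1B_2$. So it fixes the label $P\cap\X^*$ and permutes the $B_j$. Hence $[B_1,u]\le A_1\cap B_1B_1^u=1$. By Lemma~\ref{label}(iv), both labels extend to $P\gen u$. This contradicts our choice.
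\end{proof}

\section{Components with non-trivial centre}\label{sec:centre}

In this section $Z\ne1$. We consider only those maximal pairs for which
$$A=R\cap Z\ne1\quad\text{and}\quad B=R\cap Z^*\ne1.$$
Each statement about such a pair also holds with the two labels interchanged.

\begin{lemma}\label{pairZ}
For such a pair the following hold.
\begin{enumerate}
\item[(i)] $C_{RW}(y)\le R$ for $y\in\lambda^*$. A subgroup of $RW$ which is conjugate into $Z$ and meets $B$ non-trivially lies in $B$.
\item[(ii)] $A_i=A$ and $B_j=B$ for all $i,j$, and $A$ and $B$ have the same order $q$.
\item[(iii)] $\lambda^*\cap W=\emptyset$, and $C_W(b)=R\cap W$ for $b\in B^\#$.
\item[(iv)] Either $B$ normalizes every $X_i$ or $q=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{label}(iv), $N_{RW}(B)=R$. Let $y\in\lambda^*$ and $P=C_{RW}(y)\ge B$. Then $y$ lies in a label of $P$, given by $\Sigma^g$ say. By Lemma~\ref{label}(i), applied to $B\gen y$, we have $B\le P\cap Z^g$. The latter group is abelian, so it lies in $R$, and hence equals $B$ by Lemma~\ref{label}(i). Thus $P\le N_{RW}(B)=R$. The second assertion of (i) now follows from Lemma~\ref{label}(i). By (i) and Lemma~\ref{commute}, $C_{X_i}(y)=A_i$ for $y\in B_j^\#$.

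\medskip\noindent(1) \emph{If $A_k=A$ for some $k$, then $\lambda^*\cap W=\emptyset$ and each $B_j$ centralizes $R\cap W$.}\medskip

Every element of $W$ centralizes some element of $X_k\setminus Z$, so the first assertion follows from (i). If $y\in B_j$ and $e\in R\cap W$, then $[y,e]\in W\cap B_jB_j^e$, and so $[y,e]=1$.

\medskip\noindent(2) \emph{If some $y\in B_j$ moves some $X_k$, then all $B_l$ equal $B$ and have order $p$.}\medskip

As $y$ centralizes $A_k$, we have $A_k\le X_k\cap X_k^y=Z$, and (1) applies. Replacing $y$ by a power, we may assume that $y^p$ normalizes $X_k$. We claim that $y^p=1$. If $Z\not\le R$, take $u\in N_Z(R)\setminus R$ with $u^p\in R$. Then $[y,u]\in A$ commutes with $y$ and $u$, so $[y^p,u]=[y,u^p]=1$, and $y^p=1$ by (i). If $Z\le R$, then $y$ centralizes $Z$. Take $u\in X_k\setminus Z$ with $[u,y^p]\in Z$. Then $u^{-1}u^y$ is centralized by $y^p$ but not by $y$. So again $y^p=1$, by (i) and (1).

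Now the elements $tt^y\cdots t^{y^{p-1}}$, $t\in X_k$, lie in $C_W(y)\le R$. So they are centralized by $B_l$. Hence $N_{B_l}(X_k)$ has index at most $p$ in $B_l$ and centralizes $X_k/Z$. It therefore centralizes $X_k'$. As $X_k'\not\le Z$, it is trivial, and (2) follows.

\medskip
For $n=2$, (ii) follows from Lemma~\ref{pair2} and Proposition~\ref{two}. Let $n\ge3$. Suppose that $B_jB_l$ normalizes $X_i$ and that $A_i<X_i$. Take $u\in X_i\setminus A_i$ normalizing $A_iB_jB_l$. By (i), commutation with $u$ is injective on $B_jB_l$. So
$$|B_jB_l|\le|A_i|.\eqno(3)$$

Assume that no $A_i$ moves an $X_j^*$ and no $B_j$ moves an $X_i$. By Lemma~\ref{sylow}, (3) or its symmetric version applies to a smallest of the $2n$ groups, say $A_1$. So all $B_j$ coincide and therefore equal $B$. The symmetric version of (3) now shows that all $A_i$ equal $A$ and have order $|B|$.

Otherwise we may assume, by (2) and symmetry, that all $B_j$ equal $B$ and have order $p$. The symmetric version of (2) or of (3) then gives $|A_i|=p$ for all $i$. This proves (ii). Parts (iii) and (iv) follow from (i), (1) and (2).
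\end{proof}

\begin{lemma}\label{closed}
No element of $W\setminus Z$ is conjugate to an element of $Z$.
\end{lemma}

\begin{proof}
Let $y$ be such an element. By Lemma~\ref{label}, $C_W(y)$ normalizes a frame $\Sigma^*$ with $y\in Z^*$, and its label differs from the one given by $\Sigma$. Extend the two labels to a maximal pair. As $C_{X_1}(y)\not\le Z$, this contradicts Lemma~\ref{pairZ}(ii).
\end{proof}

\begin{lemma}\label{layer}
Suppose that $B$ normalizes $X_1$ and $X_2$. Define $Y_0=1$ and $Y_{k+1}=\{z\in Z\mid[B,z]\le Y_k\}$. Then there is $k\ge1$ such that, with $Y=Y_k$ and $M_i=\{x\in X_i\mid[B,x]\le Y\}$, the following hold for $i=1,2$.
\begin{enumerate}
\item[(i)] $M_1\ne M_2$ and $M_i\not\le Z$.
\item[(ii)] For $b\in B^\#$, the map $x\mapsto[b,x]$ is a homomorphism of $M_i$ onto $Y$.
\item[(iii)] There is $w_i\in N_{X_i}(M_iB)$ such that $b\mapsto[b,w_i]Y$ is an isomorphism from $B$ to $M_i/Y$.
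\item[(iv)] $M_i$ is abelian and $[M_i,w_i]\le A$.
\item[(v)] The group $C=R\cap M_1M_2$ satisfies $CM_i=M_1M_2$. In particular $C>A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any $k\ge0$ such that, for all $b\in B^\#$ and $i=1,2$,
$$C_{X_i/Y}(b)=C_{X_i/Y}(B).\eqno(*)$$
This holds for $k=0$, where $M_i=A$. The map in (ii) is a homomorphism with kernel $A$, so $|M_i:Y|\le q$. As $B$ centralizes $M_i'$ but not $X_i'$, we have $M_i<X_i$. Take $w_i\in X_i\setminus M_i$ normalizing $M_iB$. The map in (iii) is a homomorphism, and is injective by $(*)$. So $|M_i:Y|=q$, and (ii) and (iii) hold.

Suppose that $M_1=M_2$. Then this group lies in $Z$ and equals $Y_{k+1}$. Let $x\in X_i$ and $b\in B^\#$ with $[x,b]\in Y_{k+1}$. For $d\in B$ we have $[x^dx^{-1},b]=[x,b]^d[x,b]^{-1}\in Y$. So $x^dx^{-1}\in Y_{k+1}$ by $(*)$. Thus $(*)$ holds for $k+1$. We therefore reach some $k\ge1$ with $M_1\ne M_2$. If $M_1\le Z$, then $M_1\le M_2$, which is impossible as the orders are equal. By symmetry (i) holds.

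Write $w=w_i$ and let $x\in M_i\setminus Y$. Since $[b,x]$ is central in $X_i$,
$$[b,x]=[b^w,x^w]=[b,x^w]\,[[b,w],x^w]\quad\text{for all }b\in B.$$
By (iii) we can choose $b\ne1$ with $[b,w]\in x^wY$. Then $[b,x]=[b,x^w]$, and so $x^w\in xA$. The identity now shows that $x$ commutes with every $[b,w]$. This proves (iv). Finally, $C$ is the kernel of $x\mapsto[b,x]$ on $M_1M_2$, so (v) follows from (ii).
\end{proof}

\begin{lemma}\label{n2}
If $n=2$, then there is no maximal pair.
\end{lemma}

\begin{proof}
Assume that there is one. Use the notation of Lemma~\ref{layer}, and put $V=AB$ and $M=M_1M_2Z$. Set
$$U=\{u\in X_1\mid[B,u]\le A\},\qquad U^*=\{v\in X_1^*\mid[A,v]\le B\}.$$
By the case $k=1$ in the proof of Lemma~\ref{layer}, $b^U=bA$ for $b\in B^\#$. Similarly $a^{U^*}=aB$ for $a\in A^\#$. So $L=\gen{U,U^*}$ is transitive on $V^\#$. As $C$ centralizes $V$, we have $[C,U]\le C_{X_1}(B)=A$ and $[C,U^*]\le C_{X_1^*}(A)=B$. Thus $L$ normalizes $BC$ and centralizes $BC/V$.

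The group $B$ and the $U^*$-conjugates of $A$ partition $V$. By Lemma~\ref{pairZ}(i) they are permuted by $L$. As $U^*$ centralizes $B$, the group $L_0=N_L(A)\cap N_L(B)$ is transitive on $B^\#$. It fixes the label of $BC$ which contains $A^\#$. So it normalizes $C=BC\cap W$ and centralizes $C/A$.

We claim that the automorphisms of $BC$ induced by $L_0$ extend in $G$ to $BM$. By Lemma~\ref{closed}, $N_G(C)$ normalizes $A$. So the label $BM\cap\X$ extends to a Sylow subgroup $S_C\geq BM$ of $N_G(C)$. With respect to the corresponding frame, $M$ is still the product of the projections of $C$, by Lemma~\ref{label}(i). Let $m\in M$ and $g\in N_G(C)$ with $m^g\in S_C$. By Lemma~\ref{reg}, $c_g$ is regular on $C\gen m$ with respect to this frame. So it extends to a regular map on $M$, and $m^g\in M$. Thus the abelian group $M$ is strongly closed, and hence normal, in the fusion system of $N_G(C)$. The claim follows.

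Let $\Gamma$ consist of the elements of $\Aut_G(BM)$ which normalize $A$, $B$ and $C$ and centralize $C/A$. Then $\Gamma$ is transitive on $B^\#$, normalizes $M$ and $Z$, and permutes $M_1Z$ and $M_2Z$. Let $\Gamma_0$ be the stabilizer of $M_1Z$. It normalizes $Y$ and the $M_i$, and it centralizes $M/Z$ by Lemma~\ref{layer}(v). Its orbits on $B^\#$ have length at least $(q-1)/2$. As $p$ is odd, $B$ is therefore an irreducible $\mathrm{GF}(p)\Gamma_0$-module.

Let $\Gamma_2\le\Aut_G(BM)$ be generated by the $\Gamma_0$-conjugates of $c_{w_2}$. It centralizes $BM/M_2$ and $M/Y$. So each $\delta\in\Gamma_2$ gives a homomorphism $b\mapsto[b,\delta]Y$, and these form a $\Gamma_0$-submodule $\Theta$ of $\Hom(B,M_2/Y)$. The image of $\Theta$ in $\Hom(B,M_2Z/Z)$ is non-zero, and the latter module is a direct sum of copies of the dual of $B$. Hence $|\Theta|\ge q$.

Suppose that $[b,\delta]\in Y$ for some $b\in B^\#$. By Lemma~\ref{layer}(ii), $b^\delta=b^x$ for some $x\in M_2$. Then $B^\delta=B^x$ by Lemma~\ref{pairZ}(i), and so $[B,\delta]\le Y$. Thus evaluation at $b$ is injective on $\Theta$, and therefore maps $\Theta$ onto $M_2/Y$. With Lemma~\ref{layer}(ii) we conclude that, for each $b\in B^\#$, all elements of $bM_2$ are conjugate to $b$.

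Choose $b\in B$ with $x_1=[b,w_1]\notin Z$, and then $x_2\in M_2$ with $c=x_1x_2\in C$. For every $a\in A$, the element $bca=(bx_2a)^{w_1}$ is conjugate to $b$. Fix $v\in U^*\setminus B$. The map $a\mapsto[a,v]$ is a bijection from $A$ to $B$, so we can choose $a$ with $[ca,v]=b^{-1}$. Then $(bca)^v=ca\in W\setminus Z$. This contradicts Lemma~\ref{closed}.
\end{proof}

\begin{lemma}\label{n3}
If $n\ge3$, then there is no maximal pair in which $B$ fixes two members of $\Sigma$ and $A$ fixes a member of $\Sigma^*$.
\end{lemma}

\begin{proof}
Suppose that $B$ normalizes $X_1$ and $X_2$ and that $A$ normalizes $X_1^*$. Use the notation of Lemma~\ref{layer}. As $n\ge3$, we have $C^\#\subseteq\lambda$. Let $c\in C\setminus A$. Suppose that $X\in\{Z^*,X_1^*\}$ is normalized by $c$ and that $B<X$. Then some $v\in X\setminus B$ satisfies $[A\gen c,v]\le B$. As $|A\gen c|>q$, it centralizes an element of $\lambda$, contrary to Lemma~\ref{pairZ}(i). Hence $Z^*=B$, and every $c\in C\setminus A$ moves $X_1^*$. So $Z=Y=A$, and the group $C/A$ of order $q$ has a regular orbit on $\Sigma^*$.

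Take $v\in X_1^*\setminus B$ with $[A,v]\le B$. Then $e=v^{-1}v^c$ centralizes $A$, and so lies in $R\cap W^*$. Therefore
$$x=[e,c]=v\,(v^c)^{-2}\,v^{c^2}\in R\cap W\cap W^*.$$
This element has exactly three non-trivial projections modulo $Z^*$. Since $\lambda^*\cap W=\emptyset$, we get $n=3$, and so $q=p=3$.

Write $A=\gen a$. It normalizes every $X_j^*$. Put $M_j^*=\{t\in X_j^*\mid[a,t]\in B\}$. By Lemma~\ref{layer}, with the labels interchanged, $|M_j^*:B|=3$ and every element of $aM_j^*$ is $X_j^*$-conjugate to $a$. As $x\in M_1^*M_2^*M_3^*$, the element $ax\in W$ is conjugate to $a$. Lemma~\ref{closed} gives $x\in A\cap W^*=1$, a contradiction.
\end{proof}

\begin{proposition}\label{Zne1}
If $Z\ne1$, then $\Sigma$ is stable.
\end{proposition}

\begin{proof}
Every essential subgroup contains $Z(S)\cap Z\ne1$. So, if $\Sigma$ is not stable, there is a maximal pair. By Lemma~\ref{n2}, $n\ge3$. By Lemma~\ref{n3} and symmetry, we may assume that $B$ fixes at most one member of $\Sigma$. Then $B=\gen b$ has order $p$ by Lemma~\ref{pairZ}(iv). It has $k\ge1$ orbits of length $p$ on $\Sigma$, and $n\le kp+1$.

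Choose one member from each of these orbits, and in it a subgroup as in Lemma~\ref{cent}(iii). Let $Q$ be the image of the product of these subgroups under the homomorphism $t\mapsto tt^b\cdots t^{b^{p-1}}$. Then $Q\le C_W(b)\le R$ and $|Q|\ge p^{2k}>n$. So $Q$ has no regular orbit on $\Sigma^*$. In a non-trivial orbit of a $p$-group, a point stabilizer fixes at least $p$ points. Hence some $x\in Q^\#$ fixes at least two members of $\Sigma^*$.

Write $x=tt^b\cdots t^{b^{p-1}}$ as above. Then $\gen{t^{\gen b}}$ is elementary abelian, and $1+b+\dots+b^{p-1}$ acts on it as $(b-1)^{p-1}$. So it contains an element $w$ with $b^w=bx$. The group $\gen{b,x}$ is normalized by $w$, and it normalizes $\Sigma^*$ and $\Sigma^{*w}$. The resulting labels are distinct, for otherwise $x\in B\cap W=1$.

Now $bx\in Z^{*w}$ fixes two members of $\Sigma^*$. Also $b\in Z^*$ fixes two members of $\Sigma^{*w}$, because $b=(bx^{-1})^w$. Extend the two labels to a maximal pair. By Lemmas~\ref{label}(ii) and \ref{pairZ}(iv), this pair contradicts Lemma~\ref{n3}.
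\end{proof}

\section{Proof of the Theorem}

Let $\K$ be maximal, and define $\fK$ as in Hypothesis~\ref{hyp1}. Suppose that there is a frame, and take one of maximal size. It is stable by Propositions~\ref{Z1} and \ref{Zne1}. By Lemma~\ref{stable}, $\F$ has a component $\Lc\in\fK$, and $\Lc/Z(\Lc)\cong\K/Z(\K)$.

Suppose that there is no frame. Then (T3) holds. By Lemma~\ref{exist}, $r=1$, which gives (T2). Furthermore, the second alternative of Lemma~\ref{dich} cannot occur. Let $P$ centralize $\K$ and contain $x\in\I(\K)$, and take $z\in Z(P)$ of order $p$. Lemma~\ref{dich} gives first $z\in\I(\K)$, and then $y\in\I(\K)$ for all $y\in P$ of order $p$. So (T1) holds and $\K$ is terminal. \qed

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $\K$ be a component of $C_\F(x)$. By (F5), $\K\subseteq E(\F)=F^*(\F)$. If $\K/Z(\K)\cong F^*(\F)$, then $\K=F^*(\F)$ is centralized by $x$. This is impossible, since $C_S(F^*(\F))=Z(F^*(\F))=1$ by \cite[Chapter 9]{A11}. So every maximal member of $\mathfrak C(\F)$ is terminal. If $\F$ is not of characteristic $p$-type, then $\mathfrak C(\F)\ne\emptyset$ by the Dichotomy Theorem \cite[II.14.3]{AKO}, and so it has a maximal member.
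\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By (T1), non-trivial subgroups of members of $\mathcal T$ lie in $\mathcal T$. Let $P\in\mathcal T$, and let $S_P\ge N_S(P)$ be a Sylow subgroup of $N_G(P)$. By Sylow's theorem and (T2), $S_P$ carries exactly one conjugate $\Lc$ of $\K$ such that $P$ centralizes $\Lc$ and meets $\I(\Lc)$. Lemma~\ref{cent}(i), applied in $C_G(z)$ for some $z\in Z(P)$ of order $p$, shows that $\Lc$ is a component of $C_G(P)$. By uniqueness it is normal in the fusion system of $N_G(P)$. This is the first assertion.

Suppose that $Q_1\ne Q_2$ are maximal in $\mathcal T$, with $P=Q_1\cap Q_2\ne1$ as large as possible. Put $P_i=N_{Q_i}(P)>P$, and take $S_P$ and $\Lc$ as above. Since $P_i\in\mathcal T$, Sylow's theorem and the uniqueness of $\Lc$ show that $P_i$ is $N_G(P)$-conjugate into $C_{S_P}(\Lc)$. This group is strongly closed by (F2), and so it contains $\gen{P_1,P_2}$. Hence $\gen{P_1,P_2}$ lies in a maximal member $Q_3$ of $\mathcal T$. The choice of $P$ gives $Q_1=Q_3=Q_2$, a contradiction.
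\end{proof}

\end{document}
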